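\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}

\title{A residually finite hyperbolic group with no linear model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We construct a residually finite Gromov hyperbolic group which is not measure equivalent to any linear group, and whose boundary is not homeomorphic to that of any linear hyperbolic group. It is obtained by gluing cocompact lattices of $\Sp(3,1)$ along quaternionic hyperplanes and along two closed geodesics of incommensurable lengths.
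\end{abstract}

\maketitle

\section{Introduction}

A group is called \emph{linear} if it embeds in $\GL_r(k)$ for some integer $r$ and some field $k$. The first non-linear hyperbolic groups are due to M.~Kapovich \cite{Kap}. His examples, like the later ones of \cite{CST,TT1}, rest on the superrigidity of quaternionic lattices \cite{Cor,GS}. It is now known that a hyperbolic group can even fail to be residually finite \cite{OAI} or sofic \cite{ST}. Residual finiteness does not restore linearity: Tholozan and Tsouvalas \cite{TT2} showed that certain cyclic amalgams of quaternionic lattices are hyperbolic, residually finite and non-linear.

One could still hope that every residually finite hyperbolic group has a \emph{linear model}, that is, a linear group resembling it in a geometric or ergodic sense. Two weak forms of resemblance are to have homeomorphic Gromov boundaries and to be measure equivalent. We show that a linear model need not exist in either sense.

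\begin{theorem}\label{main}
There is a torsion-free residually finite hyperbolic group $G$ with the following property. Let $H$ be a countable group such that either
\begin{itemize}
\item[(i)] $H$ is hyperbolic and $\partial H$ is homeomorphic to $\partial G$, or
\item[(ii)] $H$ is measure equivalent to $G$.
\end{itemize}
Then $H$ has an infinite subgroup whose image is finite under every homomorphism $H\to\GL_r(k)$, for every $r$ and every field $k$. In particular, $H$ is not linear.
\end{theorem}

No regularity is assumed on the homeomorphism in (i), and no integrability on the coupling in (ii). By (i), no group quasi-isometric to $G$ is linear, and $\partial G$ is not homeomorphic to the limit set of any Anosov representation. By (ii), no free ergodic probability measure preserving action of $G$ is orbit equivalent to a free action of a linear group. Two such actions cannot have isomorphic crossed product von Neumann algebras either, by the uniqueness of Cartan subalgebras proved by Popa and Vaes \cite{PV}.

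Outside the class of hyperbolic groups, the residually finite groups $\mathrm{Out}(F_n)$, $n\geq4$, are not measure equivalent to linear groups. This follows from their non-linearity and the rigidity theorem of Guirardel and Horbez \cite{GH}. Theorem \ref{main} leaves open the harder question of whether an infinite residually finite hyperbolic group can have \emph{only} finite linear images. Our group, like those of \cite{TT2}, has infinite virtually free quotients.

Here is the idea of the construction. The obstruction of \cite{TT1} compares two translation lengths in a symmetric space, and neither a homeomorphism nor a measurable coupling has any reason to respect lengths. We therefore encode the symmetric space in combinatorial data that both of them preserve. Let $X$ be the quaternionic hyperbolic space of quaternionic dimension $3$. The \emph{nerve} of a family $\cP$ of quaternionic hyperplanes of $X$ is the simplicial complex with vertex set $\cP$ in which $P_1,\dots,P_m$ span a simplex when $\partial P_1\cap\dots\cap\partial P_m\neq\emptyset$.

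\begin{theorem}\label{nerve}
There are a cocompact lattice $\Gamma_0<\Sp(3,1)$ and a locally finite $\Gamma_0$-invariant family $\cP$ of quaternionic hyperplanes of $X$ such that every automorphism of the nerve of $\cP$ is induced by a unique isometry of $X$. These isometries form a cocompact lattice $\Gamma^+$ in $\mathrm{Isom}(X)=\PSp(3,1)$.
\end{theorem}

We attach an auxiliary lattice along each hyperplane of $\cP$, so that the nerve can be read from the intersections of the vertex stabilizers in a Bass--Serre tree. We then identify two closed geodesics whose lengths have irrational ratio. This mismatch survives the passage to commensurable subgroups, and every group $H$ as in Theorem \ref{main} inherits it.

Several ideas are borrowed. Kapovich and Kleiner \cite{KK} rigidified the boundaries of two-dimensional hyperbolic groups by amalgamating along crossing subgroups. Ratios of lengths across cyclic edges appear as quasi-isometry invariants in the work of Cashen and Martin \cite{CM}. Our treatment of measure equivalence follows Furman \cite{Fur} and Kida's study of amalgams of Kazhdan groups \cite{Kida}. Intersection patterns of subgroups play a similar role in \cite{HH}. The proof of residual finiteness adapts the one in \cite{TT2}.

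\section{An obstruction to linearity}

We write $\ell(g)$ for the translation length of $g$ in the relevant symmetric space. Superrigidity is used only through the following result.

\begin{theorem}[{\cite[Thm.~1.3]{TT1}, see also \cite[Thm.~2.1]{TT2}}]\label{TT}
Let $\Lambda_1,\Lambda_2$ be lattices in $\Sp(d,1)$, $d\geq2$, and let $g_j\in\Lambda_j$ be elements of infinite order with $\ell(g_1)\neq\ell(g_2)$. Then $\Lambda_1$ and $\Lambda_2$ have finite image under every finite-dimensional representation of $\Lambda_1\ast_{g_1=g_2}\Lambda_2$ over any field.
\end{theorem}

We need a version that allows finite kernels.

\begin{lemma}\label{obstruction}
Let $H_1,H_2$ be subgroups of a group $H$. Let $\theta_j:H_j\to\PSp(3,1)$ be homomorphisms with finite kernels whose images are cocompact lattices. Suppose that, for some $h\in H_1\cap H_2$, the numbers $\ell(\theta_1(h))$ and $\ell(\theta_2(h))$ are positive and distinct. Then $\rho(H_1)$ is finite for every homomorphism $\rho:H\to\GL_r(k)$.
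\end{lemma}

\begin{proof}
The group $\rho(H_j)$ is finitely generated and linear, hence residually finite. So $H_j$ has a finite-index subgroup $H_j'$ such that $\rho$ is trivial on $H_j'\cap\ker\theta_j$. Then $\rho|_{H_j'}$ factors through $\theta_j(H_j')$, and defines a representation $\rho_j$ of the preimage $\Lambda_j$ of $\theta_j(H_j')$ in $\Sp(3,1)$.

Choose $m\geq1$ with $h^m\in H_1'\cap H_2'$, and a lift $g_j\in\Lambda_j$ of $\theta_j(h^m)$. We have $\rho_1(g_1)=\rho(h^m)=\rho_2(g_2)$. By Theorem \ref{TT}, the group $\rho(H_1')=\rho_1(\Lambda_1)$ is finite.
\end{proof}

\section{A rigid arrangement of hyperplanes}\label{s:arrangement}

Let $K=\Q(\sqrt2)\subset\R$, let $D$ be the algebra of Hamilton quaternions with coefficients in $K$, and let $\cO\subset D$ be the order of quaternions with coefficients in $\Z[\sqrt2]$. On the right $D$-module $D^4$ consider the Hermitian form
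\[
q(x)=-\sqrt2\,|x_0|^2+|x_1|^2+|x_2|^2+|x_3|^2 .
\]
We identify $X$ with the space of negative lines of $q$ in $\mathbb H^4$, so that $\partial X$ is a sphere of dimension $11$. The Galois conjugate of $q$ is definite. Hence $q$ is anisotropic on $D^4$, and the group $\Gamma_0$ of $D$-linear isometries of $q$ preserving $\cO^4$ is a cocompact lattice in $\Sp(3,1)$.

Through its action on $\cO^4$, we regard $\Gamma_0$ as a subgroup of $\GL_{32}(\Z)$. Let $\Gamma(n)$ be the kernel of reduction modulo $3^n$. Say that $\gamma$ has \emph{level} $n\geq1$ if it lies in $\Gamma(n)\smallsetminus\Gamma(n+1)$. In that case the binomial formula shows that $\gamma^3$ has level $n+1$, and that $\gamma^m$ has level $n$ when $3\nmid m$. In particular $\Gamma(1)$ is torsion-free, and we also regard it as a subgroup of $\PSp(3,1)$.

A quaternionic subspace of $X$ is \emph{rational} if it is defined by a subspace of $D^4$. Rational points are dense in $X$, and rational hyperplanes are dense among hyperplanes. Since $q$ is anisotropic, every subspace of $D^4$ is non-degenerate, and the stabilizer in $\Gamma_0$ of a rational subspace acts cocompactly on it. Two distinct hyperplanes which meet do so along a quaternionic line.

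By an \emph{arrangement} we mean a union of finitely many $\Gamma_0$-orbits of rational hyperplanes. It is locally finite, by cocompactness of the stabilizers. For members $P_1,\dots,P_m$ of an arrangement, the following conditions are equivalent:
\begin{equation}\label{eq:simplex}
\bigcap_i\partial P_i\neq\emptyset;\qquad
\dim\bigcap_i P_i>0;\qquad
\bigcap_i\mathrm{Stab}_{\Gamma_0}(P_i)\ \text{is infinite}.
\end{equation}
Indeed, the first implies the second by non-degeneracy. If the second holds, only finitely many members of the arrangement contain $\bigcap P_i$. The common stabilizer then has finite index in the stabilizer of $\bigcap P_i$, so it acts cocompactly on this subspace and is infinite. Finally, an infinite common stabilizer contains a loxodromic element, whose axis lies in every $P_i$.

Given an arrangement $\cP$, define a graph $\cE$ as follows. A vertex is a set of three pairwise intersecting members of $\cP$ which does not span a simplex of the nerve. Two distinct vertices are adjacent if the hyperplanes in their union intersect pairwise. This graph depends only on the nerve.

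\begin{lemma}\label{cocompact}
The group $\Gamma_0$ acts on $\cE$ with finite vertex stabilizers and finitely many orbits of vertices and edges.
\end{lemma}

\begin{proof}
The stabilizers are finite by \eqref{eq:simplex}. As $\cP$ is locally finite and $\Gamma_0$ is cocompact, it remains to show that any finite set of pairwise intersecting hyperplanes $P_1,\dots,P_m$ meets a ball of uniformly bounded radius.

Fix $o\in X$ and let $y_i$ be its projection to $P_i$. We may assume that $d(o,y_1)\geq d(o,y_i)$ for all $i$. Choose $z_i\in P_1\cap P_i$. By hyperbolicity, $y_1$ is uniformly close to $[o,z_i]$, hence to $[o,y_i]\cup[y_i,z_i]$. If it is close to $[o,y_i]$, then it is close to $y_i$, because $d(o,y_1)\geq d(o,y_i)$. In either case $y_1$ is uniformly close to $P_i$.
\end{proof}

\begin{lemma}\label{component}
There is an arrangement $\cP$ for which $\cE$ has a $\Gamma_0$-invariant connected component $\cE_0$ with the following properties. Every member of $\cP$ occurs in a vertex of $\cE_0$, and some vertex of $\cE_0$ consists of three hyperplanes meeting in exactly one point.
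\end{lemma}

\begin{proof}
Call two triples of hyperplanes \emph{compatible} if the six hyperplanes are distinct and intersect pairwise, and each triple meets in exactly one point. This condition is symmetric and $\Sp(3,1)$-invariant. It is also open, since it says that certain Gram matrices of normal vectors are positive definite.

Let $\tau$ be the triple of hyperplanes $x_1=0$, $x_2=0$, $x_3=0$. A generic triple $\tau'$ through their common point is compatible with $\tau$. Fix a finite generating set of $\Gamma_0$. For each generator $s$, choose a sequence $1=g_0,g_1,\dots,g_m=s$ in the connected group $\Sp(3,1)$, with steps so small that consecutive terms of
\[
g_0\tau,\ g_0\tau',\ g_1\tau,\ g_1\tau',\ \dots,\ g_{m-1}\tau',\ g_m\tau
\]
are compatible. The first and last terms are rational. By openness, we may perturb the other terms to rational triples while keeping consecutive terms compatible.

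Let $\cP$ be the union of the $\Gamma_0$-orbits of all the hyperplanes in these finitely many sequences. Each sequence is a path in $\cE$ from $\tau$ to $s\tau$. Thus the component $\cE_0$ of $\tau$ is invariant under every generator, and it contains all the translates of these paths.
\end{proof}

From now on, $\cP$ is the arrangement given by Lemma \ref{component}.

\begin{proof}[Proof of Theorem \ref{nerve}]
The group $\Gamma(1)$ acts freely on the vertices of $\cE$, so we can choose a $\Gamma(1)$-equivariant map $c$ from these vertices to $X$. Since there are finitely many orbits, $c(\sigma)$ is uniformly close to each of the three hyperplanes in $\sigma$. The stabilizer in $\Gamma(1)$ of a component of $\cE$ acts properly and cocompactly on that component. If this stabilizer has finite index, then $c$ is a quasi-isometry from the component to $X$. This applies to $\cE_0$.

Let $a$ be an automorphism of the nerve. It induces an automorphism of $\cE$. The stabilizer $\Lambda<\Gamma(1)$ of $a\cE_0$ is quasi-isometric to $\cE_0$, so it is a torsion-free hyperbolic group with boundary $S^{11}$. By Bestvina and Mess \cite{BM}, its cohomological dimension is $12$. The aspherical $12$-manifold $\Lambda\backslash X$ is therefore closed, and $\Lambda$ has finite index.

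It follows that $c$ is also a quasi-isometry from $a\cE_0$ to $X$, so $a$ induces a quasi-isometry of $X$. By Pansu's theorem \cite{Pansu}, every quasi-isometry of $X$ is at bounded distance from an isometry. We obtain an isometry $g$ such that
\[
\sup_{\sigma\in\cE_0}d\big(g\,c(\sigma),c(a\sigma)\big)<\infty .
\]
Let $P\in\cP$, and let $\sigma$ be a vertex of $\cE_0$ containing $P$. As $\gamma$ ranges over the stabilizer of $P$ in $\Gamma(1)$, the points $c(\gamma\sigma)$ form a set at finite Hausdorff distance from $P$. Each triple $a\gamma\sigma$ contains $aP$. Hence $gP$ lies in a bounded neighbourhood of $aP$, which forces $gP=aP$. Thus $g$ induces $a$.

Let $Y$ be the set of points $y$ such that $\{y\}$ is the intersection of three members of $\cP$. It is non-empty, closed, discrete and $\Gamma_0$-invariant. An isometry fixing $Y$ pointwise acts trivially on $\partial X$, so it is trivial. This proves that $g$ is unique. Moreover, the closure of the group $\Gamma^+$ of isometries preserving $\cP$ preserves $Y$, so its identity component is trivial. Hence $\Gamma^+$ is discrete. It contains $\Gamma(1)$, so it is a cocompact lattice.
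\end{proof}

\section{The group and its residual finiteness}

\begin{lemma}\label{axes}
There are elements $\beta_1,\beta_2\in\Gamma(1)$ of infinite order such that $\ell(\beta_1)/\ell(\beta_2)\notin\Q$ and whose axes $\alpha_1,\alpha_2$ are contained in no member of $\cP$.
\end{lemma}

\begin{proof}
Choose a negative vector $x\in D^4$ representing a point outside $\bigcup\cP$. Let $y_1\in D^4$ be a non-zero vector orthogonal to $x$, and set $y_2=y_1(1+\mathbf i+\mathbf j)$, so that $q(y_2)=3q(y_1)$. Put
\[
L_j=K\Big(\sqrt{-q(x)q(y_j)}\Big)\subset\R .
\]
These are quadratic extensions of $K$, each with two real places and one complex place. They are distinct because $3$ is not a square in $K$. By Dirichlet's unit theorem, $L_j$ contains a unit $\lambda_j>1$ of norm $1$ over $K$.

The restriction of $q$ to $xK\oplus y_jK$ is a multiple of the norm form of $L_j$. So multiplication by $\lambda_j$ is an isometry of this plane. Extend it $D$-linearly, and by the identity on the orthogonal complement. The resulting isometry preserves a $\Z$-lattice of $D^4$, so it has a positive power $\beta_j$ in $\Gamma(1)$. The axis of $\beta_j$ passes through the point represented by $x$. Up to a normalization of the metric, $\ell(\beta_j)$ is a positive integer multiple of $\log\lambda_j$.

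If $\lambda_1^m=\lambda_2^n$ with $m,n\geq1$, then this number belongs to $L_1\cap L_2=K$ and has norm $1$ over $K$. It is then equal to $\pm1$, which is absurd.
\end{proof}

We may assume that $\beta_j$ generates the stabilizer of $\alpha_j$ in $\Gamma(1)$. Let $n_0$ be at least the level of both $\beta_1$ and $\beta_2$, and put $\Gamma=\Gamma(n_0)$. By the behaviour of levels under powers, the stabilizer of $\alpha_j$ in $\Gamma$ is generated by a power $\gamma_j$ of $\beta_j$ of level exactly $n_0$. Thus
\begin{equation}\label{eq:gamma}
\ell(\gamma_1)/\ell(\gamma_2)\notin\Q,\quad\text{and $\gamma_1,\gamma_2$ have order $3^{n-n_0}$ in $\Gamma/\Gamma(n)$ for $n\geq n_0$.}
\end{equation}

Let $P_1,\dots,P_s$ represent the $\Gamma$-orbits in $\cP$, and let $M_i$ be the stabilizer of $P_i$ in $\Gamma$. We have
\begin{equation}\label{eq:closed}
\bigcap_{n\geq n_0}B\,\Gamma(n)=B\qquad\text{for }B=M_i\text{ and for }B=\langle\gamma_j\rangle .
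\end{equation}
Indeed, $B$ is the centralizer in $\Gamma$ of an integral matrix $R$, namely a multiple of the reflection in $P_i$, or $\gamma_j$ itself. An element of the left-hand side commutes with $R$ modulo every power of $3$, so it commutes with $R$.

The elements $g\in\Gamma\smallsetminus M_i$ such that $gP_i$ meets $P_i$ form finitely many double cosets of $M_i$. By \eqref{eq:closed}, there is $n_1\geq n_0$ such that, for each $i$, the group
\[
\Delta_i=M_i\,\Gamma(n_1)
\]
avoids these double cosets. Distinct $\Delta_i$-translates of $P_i$ are then disjoint.

Consider the following graph of groups. It has one vertex with group $\Gamma$, and a loop at this vertex which identifies $\gamma_1$ with $\gamma_2$. For each $i$ it has one further vertex, whose group is a copy of $\Delta_i$, joined to the first vertex by an edge with group $M_i$. Let $G$ be its fundamental group:
\[
G=\big\langle\,\Gamma,\Delta_1,\dots,\Delta_s,t\ \big|\ \text{the two copies of each $M_i$ agree},\ \ t\gamma_1t^{-1}=\gamma_2\,\big\rangle .
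\]

Let $T$ be the Bass--Serre tree, $V$ its vertex set, and $v_0$ the vertex fixed by $\Gamma$. We call the vertices in the orbit of $v_0$ \emph{central}. The edges above the loop are \emph{axial edges}, and the others are \emph{hyperplane edges}. Both ends of an axial edge are central, and exactly one end of a hyperplane edge is central. Stabilizers in $G$ are denoted by $G_v$ and $G_e$.

\begin{lemma}\label{intersections}
Let $v,w$ be distinct vertices of $T$. The group $G_v\cap G_w$ acts properly and cocompactly
\begin{itemize}
\item[(a)] on the quaternionic hyperbolic plane, if $v,w$ span a hyperplane edge;
\item[(b)] on $\R$, if $v,w$ span an axial edge;
\item[(c)] on real hyperbolic $4$-space, if $v,w$ are joined to the same central vertex by hyperplane edges whose hyperplanes meet.
\end{itemize}
In every other case it is trivial.
\end{lemma}

\begin{proof}
The edges at $v_0$ correspond bijectively and $\Gamma$-equivariantly to the members of $\cP\sqcup\Gamma\alpha_1\sqcup\Gamma\alpha_2$. The last two orbits are distinct by \eqref{eq:gamma}. The edges at the vertex fixed by $\Delta_i$ correspond to the $\Delta_i$-translates of $P_i$. Cases (a), (b) and (c) follow from Section \ref{s:arrangement}, since a quaternionic line is a real hyperbolic $4$-space.

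Suppose that a non-trivial element fixes two distinct edges at a vertex. Its axis lies in both of the corresponding subspaces. By the choice of $\Delta_i$ and of $\alpha_1,\alpha_2$, the vertex is central and the two subspaces are intersecting hyperplanes. In particular, a segment of length three has trivial pointwise stabilizer, because its middle edge would be a hyperplane edge with two central ends.
\end{proof}

\begin{proposition}\label{RF}
The group $G$ is torsion-free, hyperbolic and residually finite. Its vertex and edge groups are quasiconvex.
\end{proposition}

\begin{proof}
The vertex groups are torsion-free and hyperbolic, and the edge groups are quasiconvex in them. The action on $T$ is acylindrical by Lemma \ref{intersections}. For such a graph of groups, the fundamental group is hyperbolic \cite{BF} and the vertex groups are quasiconvex \cite{IK}.

For $n\geq n_1$, reduce every vertex group modulo $\Gamma(n)$. The two embeddings of each edge group induce the same quotient of it. This is clear for $M_i$, and follows from \eqref{eq:gamma} for the loop. We obtain a finite graph of finite groups, and a homomorphism from $G$ onto its fundamental group $G_n$.

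Write a non-trivial element of $G$ as a reduced word in the graph of groups. Being reduced and non-trivial requires only that finitely many elements of vertex groups avoid certain edge groups, or the identity. By \eqref{eq:closed}, these conditions persist in $G_n$ for large $n$. So the element survives in $G_n$, which is virtually free and hence residually finite.
\end{proof}

\section{Automorphisms of the tree}

Let $\cA$ be the group of automorphisms of $T$ which preserve the two types of edges, and which preserve the collection of finite subsets of $V$ having infinite pointwise stabilizer in $G$. It is a closed subgroup of the Polish group $\mathrm{Sym}(V)$. The action of $G$ on $T$ gives a homomorphism $G\to\cA$. The group $\cA$ preserves the set of central vertices, since these are the ends of axial edges.

For each central vertex $v$, fix $u_v\in G$ with $u_vv_0=v$. If $a\in\cA$, then $u_{av}^{-1}\,a\,u_v$ fixes $v_0$ and permutes the hyperplane edges at $v_0$. By \eqref{eq:simplex}, this permutation is an automorphism of the nerve of $\cP$. Theorem \ref{nerve} identifies it with an element $\kappa(a,v)\in\Gamma^+$, and
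\begin{equation}\label{eq:cocycle}
\kappa(ab,v)=\kappa(a,bv)\,\kappa(b,v).
\end{equation}
The map $\kappa(\cdot,v)$ restricts to an isomorphism from $G_v$ to $\Gamma$. The ends $v_1,v_2$ of an axial edge $e$ can be numbered so that $\kappa(G_e,v_j)$ is conjugate in $\Gamma$ to $\langle\gamma_j\rangle$.

Both parts of Theorem \ref{main} will be deduced from the following criterion. Here two subgroups are \emph{commensurable} if their intersection has finite index in each.

\begin{proposition}\label{criterion}
Let $\theta:H\to\cA$ be a homomorphism, and let $w_1,w_2$ be the ends of an axial edge. Let $H_j$ be the stabilizer of $w_j$ in $H$, and define $\theta_j:H_j\to\Gamma^+$ by $\theta_j(h)=\kappa(\theta(h),w_j)$. Suppose that, for $j=1,2$,
\begin{itemize}
\item[(1)] $\theta_j$ has finite kernel and its image has finite index;
\item[(2)] $\theta_j(H_1\cap H_2)$ is commensurable with a conjugate of $\langle\gamma_j\rangle$ in $\Gamma^+$.
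\end{itemize}
Then $H_1$ is infinite, and has finite image under every homomorphism $H\to\GL_r(k)$.
\end{proposition}

\begin{proof}
By (2), the group $H_1\cap H_2$ contains an element $h$ of infinite order. By (1), both $\theta_1(h)$ and $\theta_2(h)$ have infinite order. By (2) again, $\ell(\theta_j(h))$ is a positive rational multiple of $\ell(\gamma_j)$. These two lengths are distinct by \eqref{eq:gamma}, so Lemma \ref{obstruction} applies.
\end{proof}

\section{Homeomorphisms of the boundary}

Put $Z=\partial G$, and let $S_v$ and $S_e$ be the limit sets of $G_v$ and $G_e$. Each $S_v$ is an $11$-sphere, and each $S_e$ is a $7$-sphere or a pair of points. For central $v$, we use $u_v$ to identify $S_v$ with $\partial X$.

We use two facts about quasiconvex subgroups \cite{GMRS}. First, the limit set of the intersection of two of them is the intersection of their limit sets. Second, the translates of the limit set of one of them form a \emph{null family}: only finitely many have diameter above any given positive number.

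\begin{lemma}\label{spheres}
Every subset of $Z$ homeomorphic to $S^{11}$ is one of the spheres $S_v$.
\end{lemma}

\begin{proof}
We first recall how edges divide $Z$; compare \cite[\S1]{Bow}. Let $\pi$ be a $G$-equivariant map from a Cayley graph of $G$ onto $T$ which sends edges to geodesic segments. The group $G_v$ acts cocompactly on $\pi^{-1}(v)$, and $G_e$ acts cocompactly on the preimage $W_e$ of the midpoint of $e$. So the sets $W_e$ are uniformly quasiconvex and form a locally finite family.

Let $\xi\in Z\smallsetminus S_e$. Geodesics between points close enough to $\xi$ miss $W_e$, so all these points project to the same side of $e$. This assigns a side of $e$ to $\xi$, in a locally constant way on $Z\smallsetminus S_e$.

Now let $\xi$ belong to $Z^0=Z\smallsetminus\bigcup_eS_e$. If $\xi\in S_v$, then all the sides assigned to $\xi$ contain $v$. If $\xi$ lies in no $S_v$, then a geodesic ray towards $\xi$ projects to a path which eventually avoids each vertex. This path converges to an end of $T$, and all the sides assigned to $\xi$ contain that end. Two distinct points cannot give the same end. Otherwise both halves of a geodesic line joining them would cross $W_e$ for infinitely many edges $e$ along a ray. By quasiconvexity, these sets $W_e$ would all pass near a fixed point of the line, contrary to local finiteness. Hence distinct points of $Z^0$ with the same side at every edge lie in a common $S_v$, and $v$ is determined by these sides.

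Let $\Sigma\subset Z$ be an $11$-sphere. A closed subset of $\Sigma$ of dimension at most $7$ is nowhere dense and has connected complement \cite[Ch.~IV]{HW}. So all the points of $\Sigma\cap Z^0$ have the same side at every edge, and $\Sigma\cap Z^0$ is dense in $\Sigma$ by Baire's theorem. Therefore $\Sigma\subset S_v$ for some $v$. Equality follows from invariance of domain.
\end{proof}

\begin{lemma}\label{homeo}
There is a homomorphism $\mathrm{Homeo}(Z)\to\cA$, $f\mapsto a_f$, such that $f(S_v)=S_{a_fv}$ for all $v$. If $v$ is central, then $f|_{S_v}$ is the boundary map of $\kappa(a_f,v)$.
\end{lemma}

\begin{proof}
By Lemma \ref{spheres}, $f$ induces a permutation $a_f$ of $V$. For $v\neq w$, the intersection $S_v\cap S_w$ is homeomorphic to $S^7$, $S^0$ or $S^3$ in cases (a), (b) and (c) of Lemma \ref{intersections}, and it is empty otherwise. Moreover, finitely many spheres $S_v$ have a common point exactly when the corresponding vertices have infinite pointwise stabilizer. So $a_f\in\cA$.

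Let $v$ be central and put $g=\kappa(a_f,v)$. Under our identifications, $f|_{S_v}$ sends $\partial P$ to $\partial(gP)$ for every $P\in\cP$. The spheres $\partial P$ are nowhere dense in $\partial X$, have dense union, and form a null family. Thus every point of $\partial X$ is a limit of such spheres with diameters tending to zero. By continuity, $f|_{S_v}$ agrees with $g$.
\end{proof}

\section{Measurable couplings}

A \emph{coupling} of two countable groups $A$ and $B$ is a non-zero standard $\sigma$-finite measure space with a measure preserving action of $A\times B$, in which each factor has a fundamental domain of finite measure. The groups are \emph{measure equivalent} if a coupling exists. Finiteness, amenability and property (T) are invariants of measure equivalence; see \cite{Fur}. All maps below are measurable, and equalities hold almost everywhere.

Given homomorphisms $\iota:A\to L$ and $\theta:B\to L$, a map $\Psi$ from a coupling $\Omega$ to $L$ is \emph{equivariant} if
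\[
\Psi\big((a,b)\omega\big)=\iota(a)\,\Psi(\omega)\,\theta(b)^{-1}.
\]

\begin{lemma}\label{couplings}
Let $\Psi:\Omega\to L$ be equivariant.
\begin{itemize}
\item[(1)] Suppose that $L=\mathrm{Sym}(V)$. For finite tuples of vertices $\mathbf v,\mathbf w$, put
\[
\Omega(\mathbf v,\mathbf w)=\{\omega:\Psi(\omega)\mathbf w=\mathbf v\}.
\]
If this set has positive measure, it is a coupling of the stabilizers $A_{\mathbf v}$ and $B_{\mathbf w}$.
\item[(2)] Suppose that $L$ is countable and $\iota$ is injective. Then $\ker\theta$ is finite, and $\theta(B)$ is commensurable with a conjugate of $\iota(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The set is invariant under $A_{\mathbf v}\times B_{\mathbf w}$, and its translates by distinct cosets of $A_{\mathbf v}$ are disjoint. So a fundamental domain for $A_{\mathbf v}$ in it has pairwise disjoint $A$-translates, and has finite measure. The same argument applies to $B_{\mathbf w}$.

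(2) Choose $f\in L$ such that $E=\Psi^{-1}(f)$ has positive measure. The $A$-translates of $E$ are disjoint, so $E$ has finite measure. The group $\ker\theta$ preserves $E$ and has a fundamental domain in it, so it is finite.

The map $\Psi$ descends to a $B$-equivariant map $\Omega/A\to\iota(A)\backslash L$. The pushforward measure is finite and $B$-invariant, and it gives positive mass to $\iota(A)f$. Hence this coset has a finite $B$-orbit. In the same way, $f\theta(B)$ has a finite $A$-orbit. These two facts say that $\iota(A)$ and $f\theta(B)f^{-1}$ are commensurable.
\end{proof}

By Lemma \ref{intersections},
\begin{equation}\label{eq:orbit}
\text{the only finite orbit of $G_v$ in $V$ is $\{v\}$.}
\end{equation}

\begin{lemma}\label{taut}
Every coupling $\Sigma$ of $G$ with itself has an equivariant map to $\cA$.
\end{lemma}

\begin{proof}
We use the theorem of Adams and Spatzier \cite{AS}, as in \cite{Kida}. It says that if a Kazhdan group preserves a finite measure, then every cocycle from this action to a countable group acting on a tree without inversions admits an equivariant map to the vertices. Non-ergodic actions are handled by ergodic decomposition.

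Each $G_v$ has property (T). Applying the theorem to its actions on the two quotients of $\Sigma$, we obtain maps $\varphi_v,\psi_w:\Sigma\to V$, for $v,w\in V$, such that
\begin{align*}
\varphi_v\big((g,h)\omega\big)&=h\,\varphi_v(\omega) &&(g\in G_v,\ h\in G),\\
\psi_w\big((g,h)\omega\big)&=g\,\psi_w(\omega) &&(g\in G,\ h\in G_w).
\end{align*}
The set $E=\{\varphi_v=w\}$ is invariant under $G_v\times G_w$. Its translates by distinct cosets of $G_w$ in the second factor are disjoint, so $E/G_w$ has finite measure. The map $\psi_w$ pushes this measure to a finite $G_v$-invariant measure on $V$. By \eqref{eq:orbit}, we get $\psi_w=v$ on $E$. By symmetry, $\varphi_v=w$ on $\{\psi_w=v\}$.

Thus $\Phi(\omega):w\mapsto\psi_w(\omega)$ is a permutation of $V$, with inverse $v\mapsto\varphi_v(\omega)$. This holds for any choice of the maps $\psi_w$, so these maps are unique. The map $\omega\mapsto\psi_{hw}((1,h)\omega)$ has the defining property of $\psi_w$, and so equals it. Hence $\Phi:\Sigma\to\mathrm{Sym}(V)$ is equivariant.

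By Lemma \ref{couplings}(1), for almost every $\omega$ and every finite tuple $\mathbf w$, the stabilizers of $\mathbf w$ and $\Phi(\omega)\mathbf w$ are measure equivalent. In particular, one is infinite if and only if the other is. In Lemma \ref{intersections}, the groups of type (a) are infinite and Kazhdan, those of type (b) are infinite and amenable, and those of type (c) are neither Kazhdan nor amenable. So $\Phi(\omega)$ preserves each type of edge, and belongs to $\cA$.
\end{proof}

To pass from self-couplings to arbitrary couplings we use the following principle, which goes back to Furman \cite{Fur}.

\begin{theorem}[{\cite[Thm.~3.5]{Kida}, \cite[Thm.~2.6]{BFS}}]\label{Furman}
Let $\iota:A\to L$ be a homomorphism from a countable group to a Polish group. Suppose that every coupling of $A$ with itself has an equivariant map to $L$. Suppose also that the Dirac mass at the identity is the only probability measure on $L$ invariant under conjugation by $\iota(A)$. Then, for every coupling $\Omega$ of $A$ with a countable group $B$, there are a homomorphism $\theta:B\to L$ and an equivariant map $\Omega\to L$.
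\end{theorem}

The homomorphism $G\to\cA$ satisfies the first hypothesis by Lemma \ref{taut}. For the second, push an invariant probability measure forward by $a\mapsto av$. The result is $G_v$-invariant, so it is the Dirac mass at $v$ by \eqref{eq:orbit}. As $v$ is arbitrary, almost every $a$ is the identity.

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{RF}, the group $G$ is torsion-free, hyperbolic and residually finite. In each of the two cases we verify the hypotheses of Proposition \ref{criterion}.

\medskip
\noindent\emph{Case} (i). Identify $\partial H$ with $Z$. Then $H$ acts properly discontinuously and cocompactly on the space $\Theta$ of triples of distinct points of $Z$. Lemma \ref{homeo} gives a homomorphism $\theta:H\to\cA$. Fix an axial edge $e$, and number its ends $w_1,w_2$ so that $\kappa(G_e,w_j)$ is conjugate to $\langle\gamma_j\rangle$.

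Let $S$ be one of $S_{w_1}$, $S_{w_2}$ and $S_e$. Let $\Theta_S\subset\Theta$ be the closed set of triples whose first two entries lie in $S$. We claim that the stabilizer of $S$ in $H$ acts cocompactly on $\Theta_S$. Choose a compact set $C$ with $HC=\Theta$. The $H$-translates of $S$ belong to a null family. So only finitely many of them, say $h_1S,\dots,h_mS$, contain the first two entries of a triple in $C$. If $\tau\in\Theta_S$ and $h\tau\in C$, then $hS=h_iS$ for some $i$. Thus $h_i^{-1}h$ stabilizes $S$ and sends $\tau$ into $h_i^{-1}C$. This proves the claim.

It follows that $H_j$ acts properly and cocompactly on the triples of distinct points of $S_{w_j}$. By Lemma \ref{homeo}, it acts there through $\theta_j$. Since $\Gamma^+$ also acts properly on these triples, condition (1) holds.

The set $\Theta_{S_e}$ is not compact, so $S_e$ has infinite stabilizer in $H$. Distinct axial edges have disjoint limit sets, so this stabilizer preserves $e$. Hence $H_1\cap H_2$ is infinite. Its image under $\theta_j$ is an infinite discrete group preserving the axis of $\kappa(G_e,w_j)$, so it is commensurable with $\kappa(G_e,w_j)$. This is condition (2).

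\medskip
\noindent\emph{Case} (ii). Let $\Omega$ be a coupling of $G$ and $H$. Theorem \ref{Furman} gives a homomorphism $\theta:H\to\cA$ and an equivariant map $\Psi:\Omega\to\cA$. Fix an axial edge with ends $w_1,w_2$. Since $V$ is countable, there is an axial edge $e$ with ends $v_1,v_2$ such that
\[
\Omega_e=\Omega\big((v_1,v_2),(w_1,w_2)\big)
\]
has positive measure. After exchanging the indices if necessary, $\kappa(G_e,v_j)$ is conjugate to $\langle\gamma_j\rangle$.

By Lemma \ref{couplings}(1), the set $\Omega(v_j,w_j)$ is a coupling of $G_{v_j}$ and $H_j$, and its subset $\Omega_e$ is a coupling of $G_e$ and $H_1\cap H_2$. By \eqref{eq:cocycle}, the map
\[
\Omega(v_j,w_j)\longrightarrow\Gamma^+,\qquad\omega\longmapsto\kappa\big(\Psi(\omega),w_j\big),
\]
is equivariant for the homomorphisms $\kappa(\cdot,v_j):G_{v_j}\to\Gamma^+$ and $\theta_j:H_j\to\Gamma^+$. The first of these is injective, and its image $\Gamma$ has finite index in $\Gamma^+$. Lemma \ref{couplings}(2) therefore gives condition (1). Applied to the restriction of the same map to $\Omega_e$, it gives condition (2).
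\end{proof}

\begin{thebibliography}{GMRS}

\bibitem[AS]{AS} S.~Adams and R.~Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. 112 (1990), 271--287.

\bibitem[BFS]{BFS} U.~Bader, A.~Furman and R.~Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013), 313--379.

\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992), 85--101.

\bibitem[BM]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.

\bibitem[Bow]{Bow} B.~H.~Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998), 145--186.

\bibitem[CST]{CST} R.~Canary, M.~Stover and K.~Tsouvalas, \emph{New nonlinear hyperbolic groups}, arXiv:1806.02544.

\bibitem[CM]{CM} C.~Cashen and A.~Martin, \emph{Quasi-isometries between groups with two-ended splittings}, Math. Proc. Cambridge Philos. Soc. 162 (2017), 249--291.

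\bibitem[Cor]{Cor} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.

\bibitem[Fur]{Fur} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem[GMRS]{GMRS} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998), 321--329.

\bibitem[GS]{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem[GH]{GH} V.~Guirardel and C.~Horbez, \emph{Measure equivalence rigidity of $\mathrm{Out}(F_N)$}, preprint, 2021.

\bibitem[HH]{HH} C.~Horbez and J.~Huang, \emph{Measure equivalence rigidity among the Higman groups}, preprint, 2022.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

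\bibitem[IKa]{IK} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001), 185--216.

\bibitem[MKa]{Kap} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005), 1915--1951.

\bibitem[KK]{KK} M.~Kapovich and B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 647--669.

\bibitem[Kid]{Kida} Y.~Kida, \emph{Rigidity of amalgamated free products in measure equivalence}, J. Topol. 4 (2011), 687--735.

\bibitem[OAI]{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pan]{Pansu} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem[PV]{PV} S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014), 215--239.

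\bibitem[ST]{ST} H.~Sandhu and A.~Thom, \emph{An example of a non-sofic hyperbolic group}, arXiv:2610.24836.

\bibitem[TT1]{TT1} N.~Tholozan and K.~Tsouvalas, \emph{Linearity and indiscreteness of amalgamated products of hyperbolic groups}, preprint, 2021.

\bibitem[TT2]{TT2} N.~Tholozan and K.~Tsouvalas, \emph{Residually finite non linear hyperbolic groups}, arXiv:2207.14356.

\end{thebibliography}

\end{document}
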